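\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\newcommand{\K}{\mathbb K}\newcommand{\kk}{\Bbbk}\newcommand{\cO}{\mathcal O}
\newcommand{\G}{\Gamma}\newcommand{\A}{\mathcal A}\newcommand{\F}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\Bs}{\mathsf B}\newcommand{\sr}{\mathsf a}
\newcommand{\Prob}{\mathbf P}\newcommand{\Ex}{\mathbf E}\newcommand{\eps}{\varepsilon}
\newcommand{\Aff}{\mathsf{Aff}}\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\Hff}{Hff}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\PGL}{\mathsf{PGL}}\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\newtheorem{thmA}{Theorem}\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{thm*}{Theorem}\newtheorem*{cor*}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}\newtheorem{cor}[prop]{Corollary}
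\theoremstyle{definition}\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\title[Non-Archimedean limit sets without hyperconvexity]{The dimension of non-Archimedean Anosov limit sets without hyperconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Hausdorff dimension of the limit set of every Zariski dense projective Anosov representation into $\PGL_d$ over a non-Archimedean local field of any characteristic. Once the representation is written over a minimal field, the dimension is the affinity exponent. For $\{\sr_1,\sr_2\}$-Anosov representations with arbitrary Zariski closure, we determine exactly when the dimension is the critical exponent of the first simple root. Both results remove the hyperconvexity assumption from a theorem of Pozzetti, Sambarino and Wienhard.
\end{abstract}

\maketitle
\tableofcontents

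\section{Introduction}

By a theorem of Sullivan \cite{Su}, the Hausdorff dimension of the limit set of a convex cocompact Kleinian group equals its critical exponent. The proof uses that round balls are mapped to round balls. A subgroup of $\PGL_d$ with $d\ge3$ turns balls of projective space into arbitrarily thin ellipsoids, and the dimension of its limit set is much harder to find.

Let $\K$ be a local field and $\G$ a non-elementary word-hyperbolic group. Write $\sigma_1\ge\dots\ge\sigma_d$ for singular values. A representation $\rho:\G\to\PGL_d(\K)$ is \emph{$\{\sr_p\}$-Anosov} if $\frac{\sigma_{p+1}}{\sigma_p}(\rho\gamma)$ decays exponentially in the word length of $\gamma$, and \emph{projective Anosov} if this holds for $p=1$. It then has boundary maps $\xi^p,\xi^{d-p}$ from $\partial\G$ to the Grassmannians. Let $\Lambda=\xi^1(\partial\G)$ be the limit set, and $h^{\sr_1}_\rho$ the critical exponent of $s\mapsto\sum_\gamma\frac{\sigma_2}{\sigma_1}(\rho\gamma)^s$. An $\{\sr_1,\sr_2\}$-Anosov representation is \emph{$(1,1,2)$-hyperconvex} if, for every $z\in\partial\G$, the projection from $\xi^{d-2}(z)$ is injective on $\Lambda\setminus\{\xi^1(z)\}$.

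\begin{thm*}[Pozzetti--Sambarino--Wienhard {\cite[Theorem A]{PSW1}}]
Over any local field, a $(1,1,2)$-hyperconvex representation satisfies $\Hff(\Lambda)=h^{\sr_1}_\rho\le\Hff(\P(\K^2))$.
\end{thm*}

Without hyperconvexity the projections overlap, and the expected dimension is the \emph{affinity exponent}, modelled on Falconer's \cite{Fa}. For $\K\ne\mathbb C$ it is the critical exponent $h^\Aff_\rho$ of $s\mapsto\sum_\gamma\varphi^s(\rho\gamma)$, where
$$\varphi^s=\frac{\sigma_2}{\sigma_1}\cdots\frac{\sigma_{p+1}}{\sigma_1}\Big(\frac{\sigma_{p+2}}{\sigma_1}\Big)^{s-p},\qquad p=\min\{\lfloor s\rfloor,d-2\}.$$
It equals $h^{\sr_1}_\rho$ when $h^{\sr_1}_\rho\le1$. The bound $\Hff(\Lambda)\le h^\Aff_\rho$ always holds \cite[Theorem 3.1]{PSW2}.

Over $\mathbb R$ there has been much progress on the reverse bound. Li--Pan--Xu \cite{LPX}, together with \cite{JLPX}, proved it for irreducible Anosov representations in $\SL_3(\mathbb R)$. Yao \cite{Ya} weakened hyperconvexity to a non-folding condition. The analogue for self-affine sets is due to B\'ar\'any--Hochman--Rapaport \cite{BHR} in the plane, Rapaport \cite{Ra} in $\mathbb R^3$, and Li--Pan--Zhang \cite{LPZ} in all dimensions.

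Less is known over non-Archimedean fields. Dang--Mehmeti \cite{DM} study the conformal case $d=2$, and Deng--Li--Qiu \cite{DLQ} treat self-affine sets with typical translations. To our knowledge, the formulas of \cite{PSW1}, which require hyperconvexity or local conformality, are the only ones available for Anosov limit sets with $d\ge3$.

\subsection{This paper}
From now on $\K$ is non-Archimedean, of any characteristic. Its absolute value is normalized so that $\Hff(\K)=1$. Call a subgroup of $\PGL_d(\K)$ \emph{full} if it is Zariski dense and is not conjugate into $\PGL_d(\kk)$ for any proper closed subfield $\kk\subset\K$.

\begin{thmA}\label{A}
Let $\rho:\G\to\PGL_d(\K)$ be projective Anosov with full image. Then the Hausdorff and box dimensions of $\Lambda$ are both equal to $h^\Aff_\rho$.
\end{thmA}

For $\K=\mathbb Q_p$, full just means Zariski dense. In general the condition on subfields cannot be omitted (Section \ref{s.ex}), but it can always be arranged by shrinking the field (\S\ref{s.field}). So every Zariski dense representation is covered.

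\begin{cor*}
Let $\rho$ be projective Anosov and Zariski dense. Let $\kk\subset\K$ be a minimal closed subfield such that $\rho$ is conjugate to some $\rho_\kk:\G\to\PGL_d(\kk)$. Then
$$\Hff(\Lambda)=h^\Aff_{\rho_\kk}/[\K:\kk].$$
In particular $\Hff(\Lambda)=h^{\sr_1}_\rho$ whenever $h^{\sr_1}_\rho\le1/[\K:\kk]$.
\end{cor*}

Our second result assumes nothing about the Zariski closure. Let $\rho$ be $\{\sr_1,\sr_2\}$-Anosov with $d\ge3$, and fix $\gamma_0\in\G$ of infinite order. Let $x_0,x_1$ be eigenvectors of $\rho(\gamma_0)$ in the dual of $\K^d$, for its largest and second largest eigenvalue. Then $f=x_1/x_0$ is the projection from $\xi^{d-2}(\gamma_0^-)$. Let $S_\rho\subset\K$ be the closed additive group generated by $f(\Lambda\setminus\{\xi^1(\gamma_0^-)\})$, and put
$$\kappa_\rho=\Hff(S_\rho)\in[0,1].$$

\begin{thmA}\label{B}
Let $\rho:\G\to\PGL_d(\K)$ be $\{\sr_1,\sr_2\}$-Anosov, with $d\ge3$. Then $\Hff(\Lambda)\ge\min\{h^{\sr_1}_\rho,\kappa_\rho\}$, and
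$$\Hff(\Lambda)=h^{\sr_1}_\rho\quad\text{if and only if}\quad h^{\sr_1}_\rho\le\kappa_\rho.$$
\end{thmA}

If $\K=\mathbb Q_p$ and $\Lambda$ spans $\K^d$, then $\kappa_\rho=1$. In that case the inequality $h^{\sr_1}_\rho\le1$, a consequence of hyperconvexity in \cite{PSW1}, is by itself necessary and sufficient for the equality proved there. We do not find the value of $\Hff(\Lambda)$ when $\rho$ is neither Zariski dense nor in the range $h^{\sr_1}_\rho\le\kappa_\rho$.

The proofs have three steps. We first pass to a semigroup whose generators contract at exactly the same rates. This follows ideas of Abels--Margulis--Soifer \cite{AMS} and of the variational principles in \cite{MS,JLPX,LL}. A Ledrappier--Young formula \cite{LY,BK} then splits the dimension of a Bernoulli measure among these rates.

The main step shows that a fast direction contributes only if all slower ones are saturated. We take two points identified by one projection and look at them through another. This source of extra dimension is also that of Li--Pan--Zhang \cite{LPZ}, who trace it to work of Wu and of Li--Pan--Tong--Xu, and who conclude with a sumset theorem on the real line. In positive characteristic $\K$ has closed subgroups of every dimension in $[0,1]$, so sumsets need not grow. We instead pass to a limit of magnifications, in the spirit of \cite{Fu,HS}, and show that it has exact translation symmetries. The argument is modelled on the drift of Benoist--Quint \cite{BQ} and Eskin--Mirzakhani \cite{EM}. The symmetries contain a module over a compact ring attached to the semigroup. In Theorem \ref{A} this ring is open, by an argument on fields of definition close to those of Vinberg \cite{Vi} and Pink \cite{Pi}.

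\subsection*{Outline of the paper}
Section \ref{s.pre} fixes notation and Section \ref{s.up} proves the upper bounds. Section \ref{s.sch} constructs the semigroups and studies their rings. Section \ref{s.ent} contains the entropy theory common to both theorems. Theorem \ref{A} is proved in Section \ref{s.A} and Theorem \ref{B} in Section \ref{s.B}. Section \ref{s.ex} gives examples.

\section{Preliminaries}\label{s.pre}

\subsection{Local fields}
Let $\cO$ be the valuation ring of $\K$, $\varpi$ a uniformizer and $q=|\varpi|^{-1}$ the order of the residue field. Logarithms and entropies are in base $q$. Vectors and matrices carry the maximum norm.

An infinite closed subfield $\kk\subset\K$ is a local field of finite index, and $|\cdot|_\K=|\cdot|_\kk^{[\K:\kk]}$ on $\kk$. A $\kk$-subspace $S\subset\K$ has $\Hff(S)=\dim_\kk S/[\K:\kk]$, and a ball of radius $R$ in $S$ is covered by $O((R/r)^{\Hff(S)})$ balls of radius $r\le R$.

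If $0<|\lambda|<1$, inverting $\lambda$ in the closed unital ring that it generates gives the closed field that it generates. The group $S_\rho$ is stable under $\lambda_0^{\pm1}$, where $f\circ\rho(\gamma_0)=\lambda_0f$. So it is a vector space over the closed field generated by $\lambda_0$.

\subsection{Anosov representations}
Let $U_p(g)$ be the span of the first $p$ columns of the left compact factor in a Cartan decomposition of $g$. We use the following facts, due to \cite{BPS} over $\mathbb R$. For local fields see \cite[Lemmas 2.3, 2.6, 3.6, 4.2 and Propositions 3.3, 3.5]{PSW1}.

\begin{itemize}
\item[(F1)] If $\rho$ is $\{\sr_p\}$-Anosov and $\gamma_n\to x\in\partial\G$, then $U_p(\rho\gamma_n)\to\xi^p(x)$, and likewise for $d-p$. The boundary maps are continuous, equivariant and nested, and $\xi^p(x)\oplus\xi^{d-p}(y)=\K^d$ for $x\ne y$.
\item[(F2)] If $\rho$ is projective Anosov, there are $C,\mu>0$ such that every geodesic ray $(\gamma_n)$ from $e$ to $x$ satisfies $\frac{\sigma_2}{\sigma_1}(\rho\gamma_{n+m})\le Ce^{-\mu m}\frac{\sigma_2}{\sigma_1}(\rho\gamma_n)$. For $n\ge C$, the point $\xi^1(\gamma_n^{-1}x)$ is at distance at least $1/C$ from $U_{d-1}(\rho\gamma_n^{-1})$.
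\end{itemize}

\subsection{Block decompositions}
Split a basis into consecutive blocks, $\K^d=V_0\oplus\dots\oplus V_r$, with $d_i=\dim V_i$ and $d_0=1$. Let $N,L,\bar N$ be the block lower unipotent, block diagonal and block upper unipotent groups. An element of the \emph{big cell} $NL\bar N$ is written $g=u(g)m(g)v(g)$. Let $m_i(g)$ be the blocks of $m(g)$ and put
$$A_i(g)=m_i(g)/m_0(g)\in\GL(V_i).$$
The maps $u,v,A_i$ make sense on $\PGL_d$. If $g$, $g'$ and $w=v(g)u(g')$ lie in the big cell, then so does $gg'$, and
\begin{equation}\label{prod}
\begin{gathered}
u(gg')=u(g)\cdot m(g)u(w)m(g)^{-1},\qquad m(gg')=m(g)m(w)m(g'),\\
v(gg')=m(g')^{-1}v(w)m(g')\cdot v(g').
\end{gathered}
\end{equation}
The group $J=1+\varpi M_d(\cO)$ lies in the big cell. The maps $u,m,v$ send $J$ to itself and preserve congruences modulo $\varpi^n$ there. The ball $\Bs=JV_0\subset\P(\K^d)$ is identified isometrically with $\varpi\cO^{d-1}\subset V_1\oplus\dots\oplus V_r$.

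We work in two settings, one for each theorem.

\begin{itemize}
\item[(A)] Here $\rho$ is as in Theorem \ref{A}. The blocks are cut at the indices $p$ for which $\sigma_p/\sigma_{p+1}$ is unbounded on $\rho(\G)$, so $d_0=d_r=1$. Given integers $0=\chi_0<\chi_1<\dots<\chi_r$, an element $g$ of the big cell has \emph{type} $\chi$ if $u(g),v(g)\in J$ and $\varpi^{-\chi_i}A_i(g)\in\GL_{d_i}(\cO)$ for all $i$.
\item[(B)] Here $\rho$ is as in Theorem \ref{B}, $r=2$ and $d_1=1$. An element $g$ of the big cell has \emph{type} $\chi=\chi_1\ge1$ if $u(g),v(g)\in J$ and $\|A_2(g)\|<|A_1(g)|=q^{-\chi}$.
\end{itemize}

If $g$ has a type, then conjugation by $m(g)$ on $N$, and by $m(g)^{-1}$ on $\bar N$, divides the norm of each off-diagonal block by at least $q$. By \eqref{prod}, types add under multiplication, and multiplying by $J$ on either side preserves the type. An element with a type maps $\Bs$ into itself by a contraction.

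\section{Upper bounds on the dimension of the limit set}\label{s.up}

Let $\Lambda_\gamma$ be the image under $\xi^1$ of the endpoints of geodesic rays from $e$ through $\gamma$, and write $\sigma_p=\sigma_p(\rho\gamma)$. By (F2), for long $\gamma$ the set $\Lambda_\gamma$ lies in a box with sides $O(\sigma_2/\sigma_1),\dots,O(\sigma_d/\sigma_1)$, whose longest side is along the line $\P(U_2(\rho\gamma))$. The covering in part (i) below is that of \cite[\S3]{PSW2}.

\begin{prop}\label{upper}
\textup{(i)} If $\rho$ is projective Anosov, the upper box dimension of $\Lambda$ is at most $h^\Aff_\rho\le h^{\sr_1}_\rho$.

\textup{(ii)} In setting \textup{(B)}, if $h^{\sr_1}_\rho>\kappa_\rho$ then $\Hff(\Lambda)<h^{\sr_1}_\rho$.
\end{prop}

\begin{proof}
(i) Let $h^\Aff_\rho<s<d-1$ and $p=\lfloor s\rfloor$. Given a small $\eps$, take on each ray the first $\gamma$ with $\sigma_{p+2}/\sigma_1\le\eps$. This ratio is then comparable to $\eps$, so $O(\varphi^s(\rho\gamma)\eps^{-s})$ balls of radius $\eps$ cover $\Lambda_\gamma$. Summing over $\gamma$, we cover $\Lambda$ with $O(\eps^{-s})$ balls.

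(ii) Fix $\eta_1\in\G$ that moves $\gamma_0^-$. For long $\gamma$, choose $\eta\in\{e,\eta_1\}$ with $\eta^{-1}\gamma_0^-$ uniformly far from $\gamma$ in $\G\cup\partial\G$. By (F1), $f\circ\rho(\eta)$ is uniformly Lipschitz on the box and uniformly bi-Lipschitz on its longest side. So two points of $\Lambda_\gamma$ whose images are within $\sigma_3/\sigma_1$ are themselves within $O(\sigma_3/\sigma_1)$.

The images lie in a ball of $S_\rho$ of radius $O(\sigma_2/\sigma_1)$. Hence $\Lambda_\gamma$ is covered by $O((\sigma_2/\sigma_3)^{\kappa_\rho})$ sets of diameter $O(\sigma_3/\sigma_1)$. As $\rho$ is $\{\sr_2\}$-Anosov, $\sigma_3/\sigma_2\le C(\sigma_2/\sigma_1)^c$ for some $c>0$. For $s>\kappa_\rho$ we get
$$\sum_\gamma\Big(\frac{\sigma_2}{\sigma_3}\Big)^{\kappa_\rho}\Big(\frac{\sigma_3}{\sigma_1}\Big)^s\le C'\sum_\gamma\Big(\frac{\sigma_2}{\sigma_1}\Big)^{s+c(s-\kappa_\rho)},$$
and this is finite for some $s<h^{\sr_1}_\rho$.
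\end{proof}

\section{Schottky systems}\label{s.sch}

Put $\Delta=\rho(\G)$. The aim of this section is to find large subsets of $\Delta$ whose elements share one type, and which retain the algebraic properties of $\Delta$.

\subsection{Elements with a type}

\begin{lemma}\label{generic}
In setting \textup{(A)} there is a finite set $F_0\subset\Delta$ with the following properties. They hold for all $p$ at once, for lifts to $\GL_d(\K)$, with uniform constants.
\begin{itemize}
\item[(i)] For all $g,g'$ there is $b\in F_0$ with $\sigma_p(gbg')\asymp\sigma_p(g)\sigma_p(g')$.
\item[(ii)] For all $g$ there is $b\in F_0$ such that the $p$-th largest eigenvalue of $bg$ has absolute value $\asymp\sigma_p(g)$.
\item[(iii)] For all $g$ there are $b,b'\in F_0$ such that the leading principal $p$-minor of $bgb'$ has absolute value $\asymp\|\wedge^pg\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\ell_p$ be nonzero linear forms on $\End(\wedge^p\K^d)$, for $1\le p\le d$. Each $\wedge^p$ is absolutely irreducible, so the conditions $\ell_p(\wedge^pb)\ne0$ define a nonempty Zariski open set, which meets $\Delta$. By compactness there are a finite set $F_0$ and $c>0$ such that, for any such forms, some $b\in F_0$ has $|\ell_p(\wedge^pb)|\ge c\|\ell_p\|$ for all $p$.

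For (i), let $\ell_p(X)$ be a suitable entry of $\wedge^pg\cdot X\cdot\wedge^pg'$. For (ii), let $\ell_p(X)=\tr(X\cdot\wedge^pg)$. For (iii), first choose $b'$ so that the first column of each $\wedge^p(gb')$ has norm $\asymp\|\wedge^pg\|$, and then choose $b$.
\end{proof}

A change of basis distorts distances and singular values by bounded factors. We choose the basis so that \emph{some $g_0\in\Delta\cap L$ has a type}, denoted $\chi^0$.

In setting (B), let $V_0,V_1$ be the top two eigenlines of $\rho(\gamma_0)$ and $V_2$ the invariant complement. Replace $\gamma_0$ by a large power, which changes neither $f$ nor $S_\rho$, and let $g_0=\rho(\gamma_0)$.

In setting (A), parts (i) and (ii) of the lemma give an element whose eigenvalues have a gap at every cut. It has no other gaps, by the choice of the cuts. Let $V_i$ be the corresponding invariant subspaces. For a suitable power $g_0$, each $A_i(g_0)$ is a power of $\varpi$ times an operator with unit eigenvalues. Such an operator preserves a lattice, and we take a basis of these lattices.

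Let $\Sigma_\chi$ be the finite set of elements of $\Delta$ of type $\chi$. The union $\Sigma$ of these sets is a semigroup.

\begin{prop}\label{cover}
There is a finite set $F\subset\Delta$ with $\Delta=F\Sigma F$.
\end{prop}

\begin{proof}
Call $h$ \emph{$C$-good} if it is in the big cell and $\|u(h)\|$, $\|v(h)\|$ and $\|A_j(h)\|\|A_i(h)^{-1}\|$, for $i<j$, are at most $C$. We claim that there are $C$ and a finite set $F_1\subset\Delta$ such that $F_1gF_1$ contains a $C$-good element for all but finitely many $g\in\Delta$.

In Gaussian elimination, the entries of the unipotent factors are $p$-minors divided by the leading $p$-minor. The entries of the $p$-th Schur complement are $(p+1)$-minors divided by the same number. So in setting (A) the claim follows from Lemma \ref{generic}(iii), and in setting (B) we only need that estimate for $p=1,2$. For long $\gamma$, choose $\eta,\eta'$ in a fixed finite set with $\eta^{-1}\gamma_0^-$ far from $\gamma$ and $\eta'\gamma_0^+$ far from $\gamma^{-1}$. The spaces $\xi^p(\gamma_0^+)$ and $\xi^{d-p}(\gamma_0^-)$ are spanned by the first $p$ and the last $d-p$ basis vectors. So the estimate for $\rho(\eta\gamma\eta')$ follows from (F1).

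In setting (B), $g_0^nhg_0^n\in\Sigma$ for every $C$-good $h$ once $n$ is large, and we are done.

In setting (A), let $\bar m(h)$ be the class of $(A_i(h))_i$ in $\prod_i(\GL(V_i)/\varpi^{\mathbb Z})$. Let $\mathcal K$ be the closure of the set of all $\bar m(h)$, for $h\in\Delta$ in the big cell. For large $n$, the number $\|A_i(h)\|\|A_i(h)^{-1}\|$ is a ratio of singular values of $g_0^nhg_0^n$ within one block. So it is uniformly bounded and $\mathcal K$ is compact.

Let $n\to\infty$ through factorials, so that $\bar m(g_0^n)\to1$. By \eqref{prod}, the element $k_n=g_0^nhg_0^nh'g_0^n$ satisfies
$$u(k_n)\to1,\qquad v(k_n)\to1,\qquad\bar m(k_n)\to\bar m(h)\bar m(h'),$$
and the gaps between its blocks tend to infinity. For fixed $h'$ in the big cell, this is uniform over $C$-good $h\in\Delta$. Thus $\mathcal K$ is a compact semigroup, hence a group. By compactness there are finitely many $h'$ such that, for every $h$, one of the products $\bar m(h)\bar m(h')$ lies in the open subgroup $\prod_i\GL_{d_i}(\cO)$. For that $h'$ and a fixed large $n$, we have $k_n\in\Sigma$ whenever $h$ is $C$-good.
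\end{proof}

Let $\varphi^s(\chi)$ be the common value of $\varphi^s$ on elements of type $\chi$ in setting (A), and let $\varphi^s(\chi)=q^{-s\chi}$ in setting (B). Let $h_\rho$ be $h^\Aff_\rho$ and $h^{\sr_1}_\rho$ respectively.

\begin{lemma}\label{mult}
\textup{(i)} There is $C_0\ge1$ such that, for every $\chi$, each point lies in at most $C_0$ of the sets $g(\Lambda\cap\Bs)$, $g\in\Sigma_\chi$.

\textup{(ii)} If $0\le s<h_\rho$, then $\sup_\chi|\Sigma_\chi|\varphi^s(\chi)=\infty$.
\end{lemma}

\begin{proof}
(i) For $g\in\Sigma$, the hyperplane $U_{d-1}(g^{-1})=v(g)^{-1}(V_1\oplus\dots\oplus V_r)$ is at distance $1$ from $\Bs$. By (F1), the Gromov product of $\gamma^{-1}$ and $y$ is therefore bounded when $\rho\gamma\in\Sigma$ and $\xi^1(y)\in\Bs$. So $\gamma$ is at bounded distance from any ray from $e$ to $\gamma y$. All elements of $\Sigma_\chi$ have the same $\sigma_2/\sigma_1$. By (F2), only boundedly many of them are near a given ray.

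(ii) The Anosov property gives $\chi_r\le C\chi_1$ in setting (A). So in both settings the number of types that occur with a given $\chi_1$ is polynomial in $\chi_1$. Also $\varphi^{s'}(\chi)\le\varphi^s(\chi)q^{-(s'-s)\chi_1}$ for $s'>s$. If the supremum were finite, $\sum_\chi|\Sigma_\chi|\varphi^{s'}(\chi)$ would converge for all $s'>s$. Proposition \ref{cover} would then give $h_\rho\le s$.
\end{proof}

\subsection{Fields of definition}\label{s.field}
Let $\Delta'\subset\PGL_d(\K)$ be a Zariski dense group, and let $\mathsf D(\Delta')\subset\SL_d(\K)$ be generated by the commutators of lifts of its elements. This group is Zariski dense in $\SL_d$, so its traces generate an infinite closed field. That field lies in every closed $\kk$ such that $\Delta'$ is conjugate into $\PGL_d(\kk)$. Hence minimal such $\kk$ exist, and the corollary in the introduction follows from Theorem \ref{A} applied over $\kk$.

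If $\Delta'\subset\PGL_d(\kk)$, then $\mathsf D(\Delta')$ spans $M_d(\kk)$ over $\kk$. By the Skolem--Noether theorem,
\begin{equation}\label{SN}
g\,\mathsf D(\Delta')\,g^{-1}\subset M_d(\kk)\quad\Longrightarrow\quad g\in\PGL_d(\kk).
\end{equation}

\begin{lemma}\label{full}
In setting \textup{(A)} there is a type $\chi^*$, with $\Sigma_{\chi^*}\ne\emptyset$, such that $\Sigma_{\chi^*+\chi}$ generates a full group whenever $\Sigma_\chi\ne\emptyset$.
\end{lemma}

\begin{proof}
By Proposition \ref{cover}, $\Sigma$ is Zariski dense. It generates a subgroup of finite index, by Neumann's lemma on finite unions of cosets.

Consider only types that occur in $\Sigma$. Let $\Delta_\chi$ be generated by the quotients $g'g^{-1}$ with $g,g'\in\Sigma_\chi$. For $g\in\Sigma_{\chi'}$, both $\Delta_\chi$ and $g\Delta_\chi g^{-1}$ lie in $\Delta_{\chi+\chi'}$. So these groups form a directed family. Their union contains all commutators $(gg')(g'g)^{-1}$ of elements of $\Sigma$, so it is infinite. Finite subgroups of a hyperbolic group have bounded order, so some $\Delta_\chi$ is infinite. The identity components of the Zariski closures stabilize to a nontrivial group normalized by $\Sigma$. Hence some $\Delta_{\chi'}$ is Zariski dense.

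Let $\kk_*$ be the closed field generated by the traces of $\mathsf D(\Delta_{\chi'})$. Choose $\chi^*$ so that $\Delta_{\chi^*}\supset\Delta_{\chi'}$ and the $\kk_*$-span of $\mathsf D(\Delta_{\chi^*})$ is maximal. Suppose that, after a conjugation, $\Delta_{\chi^*}\subset\PGL_d(\kk)$. Then $\kk_*\subset\kk$, so $\mathsf D(\Delta_\chi)\subset M_d(\kk)$ for every $\chi$. By \eqref{SN}, $\Sigma\subset\PGL_d(\kk)$. So a normal subgroup of finite index of $\Delta$ lies in $\PGL_d(\kk)$, and by \eqref{SN} again so does $\Delta$. Thus $\kk=\K$.
\end{proof}

\begin{defi}
A \emph{Schottky system} is a set $\A=\Sigma_\chi$ that contains an element $a\in L$. We write $\A^*$ for the set of finite words in $\A$, including the empty one, and identify words with their products. The \emph{ring} $R_i$ is the closed subring of $M_{d_i}(\cO)$ generated by all $A_i(h)$, $h\in\A^*$.
\end{defi}

\begin{cor}\label{system}
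Let $0\le s<h_\rho$. In setting \textup{(A)}, after a change of basis by an element of $J$, there is a Schottky system that generates a full group and has $|\A|\varphi^s(\chi)\ge C_0$. In setting \textup{(B)} this inequality holds for $\A=\Sigma_{n\chi^0}$, with $a=g_0^n$, for infinitely many $n$.
\end{cor}

\begin{proof}
In setting (A) use Lemmas \ref{mult}(ii) and \ref{full}, with $|\Sigma_{\chi^*+\chi}|\ge|\Sigma_\chi|$. It remains to conjugate one element $a$ into $L$ by $J$. By \eqref{prod}, $v_\infty=\lim v(a^n)$ exists and $a'=v_\infty av_\infty^{-1}\in NL$. Then $u_\infty=\lim u(a'^n)$ exists and $u_\infty^{-1}a'u_\infty\in L$.

In setting (B) choose $\chi$ with $|\Sigma_\chi|\ge C_0^2q^{s\chi}$. By Lemma \ref{mult}(i), multiplication $\Sigma_\chi\times\Sigma_{\chi'}\to\Sigma_{\chi+\chi'}$ is at most $C_0$-to-one. So $|\Sigma_{e\chi}|\ge C_0q^{se\chi}$ for all $e\ge1$. Take $e$ divisible by $\chi^0$.
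\end{proof}

\begin{prop}\label{ring}
In setting \textup{(A)}, let $\A$ be a Schottky system that generates a full group $\Delta'$. Then $R_i$ is open in $\End(V_i)$ for $0<i<r$.
\end{prop}

\begin{proof}
\emph{Step 1: a subfield.} The semigroup $\A^*$ is Zariski dense, so $R_i$ spans $\End(V_i)$ over $\K$. By \cite{Rz} there is a multilinear noncommutative polynomial $P$ with integer coefficients whose values on $\End(V_i)$ are scalar and not all zero. So $c=P(A_i(a)X_1,X_2,\dots)\ne0$ for some $X_j\in R_i$. This is a scalar in $R_i$ with $|c|<1$.

Hence $R=R_i[1/c]$ is a finite-dimensional algebra over a local subfield, and $R_i$ is open in it by Baire's theorem. Since $R$ spans $\End(V_i)$, it is prime, hence simple. Its centre is the closed field $\kk=R\cap\K$, and $R\otimes_\kk\K=\End(V_i)$. We must show that $\kk=\K$.

\emph{Step 2: a $\kk$-form of $\PGL_d$.} View $M_d(\K)$ as a vector space over $\kk$, and let $\mathbf H$ be the closure in $\GL_d(\K)$ of the lifts of $\A^*$ for the $\kk$-Zariski topology. It is the group of $\kk$-points of a smooth algebraic group, hence a $\kk$-analytic manifold. Its Lie algebra $\mathfrak h\subset M_d(\K)$ contains a non-scalar matrix, because $\Delta'$ is infinite. By density, $A_i(h)\in R$ for all $h\in\mathbf H$ in the big cell.

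Let $X\in\mathfrak h$, and let $E_{d1},E_{1d}$ be the elementary matrices. We claim that $1+X_{d1}E_{d1}\in\mathbf H$. Put $\nu=A_r(a)\in\K$. The map $Y\mapsto a^{-n}Ya^n$ multiplies the $(d,1)$ entry by $\nu^{-n}$ and expands the other blocks by $o(|\nu|^{-n})$. Some positive power of $\nu$ is a unit times a power of $c$, and the powers of a unit accumulate at $1$. So along a sequence $n\to\infty$ there are $\eps_n\in\kk$ with $\eps_n\nu^{-n}\to1$. Choose $h_n=1+\eps_nX+O(|\eps_n|^2)$ in $\mathbf H$. Then $a^{-n}h_na^n\to1+X_{d1}E_{d1}$, as claimed. In the same way $1+X_{1d}E_{1d}\in\mathbf H$.

Let $X,Y\in\mathfrak h$ with $X_{1d}Y_{d1}\ne-1$. Because $0<i<r$, the value of $A_i$ at $(1+X_{1d}E_{1d})(1+Y_{d1}E_{d1})$ is the scalar $(1+X_{1d}Y_{d1})^{-1}$. Hence
\begin{equation}\label{pair}
X_{1d}Y_{d1}\in\kk\qquad\text{for all }X,Y\in\mathfrak h.
\end{equation}
By Zariski density, some $\Delta'$-conjugate of a non-scalar element of $\mathfrak h$ has $(d,1)$ entry $t\ne0$. By the claim $1+\kk\,tE_{d1}\subset\mathbf H$, so $tE_{d1}\in\mathfrak h$. Let $W_0\subset\mathfrak h$ be the $\kk$-span of the $\Delta'$-conjugates of $tE_{d1}$. It spans $\mathfrak{sl}_d(\K)$ over $\K$, and by \eqref{pair} the form $\tr(XY)$ is $\kk$-valued on it. This form is nondegenerate on the quotient $W$ of $\mathfrak{sl}_d(\K)$ by its scalars. So the image of $W_0$ is a $\Delta'$-invariant $\kk$-structure on $W$.

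The map $\Ad:\PGL_d\to\GL(W)$ is a closed immersion in every characteristic. Indeed it is injective on points. It is injective on the Lie algebra because $d\ge3$, so a bracket with an elementary matrix, which has rank at most $2$, is scalar only if it is zero. Thus the Zariski closure of $\Ad\Delta'$ is a $\kk$-form $\mathbf G$ of $\PGL_d$ with $\Delta'\subset\mathbf G(\kk)$.

\emph{Step 3: the form is split.} The grading of $W$ by the absolute values of the eigenvalues of $\Ad a$ is defined over $\kk$. So the cocharacter with weights $\chi_0,\dots,\chi_r$ is defined over $\kk$, and hence so are $N,L,\bar N$ and the map $m$. On the dense set $m(\A^*)$ of $\kk$-points, the character $\psi=\det A_i$ of $L$ takes values in $\kk$, as they are reduced norms from $R$. So $\psi$ is defined over $\kk$, and is fixed by the Galois action on the Dynkin diagram.

In the usual coordinates $\epsilon_1,\dots,\epsilon_d$ on the diagonal, $\psi$ involves $\epsilon_1$ but not $\epsilon_d$. So it is not fixed by the symmetry $\epsilon_p\mapsto-\epsilon_{d+1-p}$, and $\mathbf G$ is an inner form. An inner form is the projective group of a central simple algebra, whose index divides the block sizes of every parabolic subgroup defined over $\kk$ \cite{Ti}. Since $d_0=1$, we get $\mathbf G\cong\PGL_d$ over $\kk$. Every automorphism of $\PGL_d$ over $\K$ is inner up to inverse transposition. So $\Delta'$ is conjugate into $\PGL_d(\kk)$, and $\kk=\K$.
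\end{proof}

\section{Entropy and magnification}\label{s.ent}

Fix a Schottky system $\A$ of type $\chi$, in either setting.

\subsection{Coordinates depending on the past}
Let $\Prob$ be the uniform Bernoulli measure on $\Omega=\A^{\mathbb Z}$, let $T$ be the left shift, and let $\F_k=\sigma(\omega_n:n\le k)$. Write $\omega=(\alpha,\beta)$, with \emph{past} $\alpha=(\omega_n)_{n\le0}$ and \emph{future} $\beta=(\omega_n)_{n\ge1}$. Put
$$v(\alpha)=\lim_nv(\omega_{-n}\cdots\omega_0),\qquad x(\beta)=\lim_n\omega_1\cdots\omega_nV_0\in\Lambda\cap\Bs.$$
By \eqref{prod} the first limit exists, and modulo $\varpi^n$ it depends only on the last $n$ letters of $\alpha$. Also $v(\alpha h)=v(v(\alpha)h)$ and $v(\cdots aah)=v(h)$ for $h\in\A^*$. Define
$$Z(\omega)=(Z_1,\dots,Z_r)=v(\alpha)x(\beta)\in\Bs,\qquad g_k(\omega)=v(\alpha)\omega_1\cdots\omega_k\quad(k\ge1).$$
Then $g_k$ has type $k\chi$, we have $m(g_{t+k})=m(g_t)\,m(g_k\circ T^t)$, and
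\begin{equation}\label{affine}
Z=u(g_k)\cdot\big(A_1(g_k)\,Z_1\circ T^k,\dots,A_r(g_k)\,Z_r\circ T^k\big).
\end{equation}
Here $u(g_k)$ adds to each coordinate an affine function of the preceding ones, with coefficients in $\cO$.

For two pasts, \eqref{prod} gives
\begin{equation}\label{hol}
m(g_k(\alpha',\beta))\,m(g_k(\alpha,\beta))^{-1}=m\big(v(\alpha')v(\alpha)^{-1}u(g_k(\alpha,\beta))\big).
\end{equation}
Modulo $\varpi^n$, this is $1$ if $\alpha$ and $\alpha'$ share their last $n$ letters. For $k\ge n$, its class modulo $\varpi^n$ depends on $\beta$ only through the first $n$ letters.

\subsection{Partial dimensions}
Write $Z_{<i}=(Z_1,\dots,Z_{i-1})$, and write $X|_n$ for $X$ modulo $\varpi^n$. Put
$$H_i=H(\omega_1\mid\F_0,Z_1,\dots,Z_i),\qquad\delta_i=(H_{i-1}-H_i)/\chi_i.$$
In setting (B) the only partial dimension we use is $\delta_1$. We have $H_0=\log|\A|$, and $H_r\le\log C_0$ by Lemma \ref{mult}(i).

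\begin{lemma}\label{LY}
\textup{(i)} The conditional information of $Z_i|_n$ given $\F_0$ and $Z_{<i}$, divided by $n$, tends to $\delta_i$ almost surely and in $L^1$. In particular $0\le\delta_i\le d_i$.

\textup{(ii)} $H(Z_i|_n\mid\F_0,Z_{<i}|_n)=\delta_in+o(n)$.

\textup{(iii)} $\Hff(\Lambda)\ge\sum_i\delta_i$.
\end{lemma}

\begin{proof}
It suffices to treat $n=k\chi_i$. By \eqref{affine}, $\F_k$ and $Z_{<i}|_n$ determine $Z_i|_n$.

(i) Let $I_k$ be the conditional information of $\omega_1$ given $\F_0$, $Z_{<i}$ and $Z_i|_{k\chi_i}$. By the chain rule and \eqref{affine}, the information in (i) equals $\sum_{t<k}(I_0-I_{k-t})\circ T^t$. We have $\Ex I_0=H_{i-1}$. The $I_k$ converge almost surely to a function of mean $H_i$, and $\sup_kI_k$ is integrable because $\A$ is finite. For such a sequence Breiman's theorem \cite{Br} gives $\frac1k\sum_{t<k}I_{k-t}\circ T^t\to H_i$ almost surely and in $L^1$.

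(ii) The lower bound follows from (i). The entropy in (ii) equals
$$H(\omega_1,\dots,\omega_k\mid\F_0,Z_{<i}|_n)-H(\omega_1,\dots,\omega_k\mid\F_0,Z_{\le i}|_n).$$
By \eqref{affine} the second term is at least $kH_i$. The first is at most
$$\sum_{t<k}H(\omega_1\mid\F_0,Z_{<i}|_{n-t\chi_i})=kH_{i-1}+o(k).$$

(iii) Fix a typical past and $\eps>0$. On a set of futures of positive measure, the informations in (i) are at least $n(\delta_i-\eps)-C$ for all $i$ and $n$. Integrating one coordinate at a time, this set gives mass $O(q^{-n\sum(\delta_i-\eps)})$ to each ball of radius $q^{-n}$. Apply the mass distribution principle.
\end{proof}

\subsection{The limit of magnifications}
We fix an index $i$, a scalar $\lambda$ with $|\lambda|=q^{-\chi_i}$, and a subgroup $S\subset V_i$ as follows.
\begin{itemize}
\item In setting (A), $i$ is arbitrary, $\lambda=\varpi^{\chi_i}$ and $S=0$.
\item In setting (B), $i=1$, $\lambda=A_1(a)$, and $S$ is any subspace of $\K$ over the closed field $\kk=R_1[1/\lambda]$.
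\end{itemize}
In setting (B), $R_1$ is open in $\kk$ by Baire's theorem. Moreover $A_1(g_k)\in\kk$, since $A_1(v(h)h')=A_1(hh')/A_1(h)$ for $h,h'\in\A^*$ and the pasts $\cdots aah$ are dense.

Let $E$ be the image of $\cO^{d_i}$ in $V_i/S$, and let $G_l=E/\lambda^lE$. Both carry the quotient norm. The cocycle $B_k=\lambda^{-k}A_i(g_k)$ acts on them by isometric automorphisms. Let $Y\in E$ be the class of $Z_i$, and $Y_k$ its class modulo $\lambda^kE$. Put $\cG_n=\F_0\vee\sigma(Z_{<i}|_n)$ for $n\le\infty$.

Fix $l$. Given $\omega$, draw $\omega'$ from the conditional law given $\cG_n$ and $Y_k$. Let $P_{k,n}(\omega)$ be the law of
$$\lambda^{-k}(Y(\omega')-Y(\omega))\in G_l,$$
and put $P_k=P_{k,\infty}$. Measures on $G_l$ carry the total variation norm. We say that $\zeta$ \emph{fixes} a measure if translation by $\zeta$ does.

\begin{lemma}\label{scenery}
The limit $\theta=\lim\frac1kH(Y_k\mid\cG_\infty)$ exists. There are measurable maps $M_l$ from $\Omega$ to the probability measures on $G_l$ with the following properties.
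\begin{itemize}
\item[(i)] $\Ex\|P_k-B_k(M_l\circ T^k)\|\to0$, and $\Ex H(M_l)=l\theta$.
\item[(ii)] $\sum_{k:\,(k+l)\chi_i\le n}\Ex\|P_{k,n}-P_k\|^2=o(n)$.
\item[(iii)] Almost surely, if $n+l\le l'$ and $\lambda^n\zeta$ fixes $M_{l'}(\omega)$, with $\zeta\in E$, then $B_n(\omega)^{-1}\zeta$ fixes $M_l(T^n\omega)$. Here $B_0=1$.
\item[(iv)] If $i=1$, the group of translations that fix $M_l$ is $\F_0$-measurable.
\end{itemize}
\end{lemma}

\begin{proof}
By Pinsker's inequality, when a conditioning is refined, the mean squared change of a conditional law is at most a constant times the drop in conditional entropy.

(i) Put $e_k=H(Y_{k+l}\mid\cG_\infty,Y_k)=\Ex H(P_k)$. By \eqref{affine}, adding $\F_t$ to the conditioning that defines $P_{k+t}$ produces $B_t(P_k\circ T^t)$. So $e_k\le e_{k+t}$ and
$$\Ex\|P_{k+t}-B_t(P_k\circ T^t)\|^2\le C(e_{k+t}-e_k).$$
The $e_k$ are bounded, so $(B_k^{-1}P_k)\circ T^{-k}$ is a Cauchy sequence in $L^2$. Let $M_l$ be its limit. The case $l=1$ shows that $\theta$ exists, and the chain rule gives $\lim e_k=l\theta$.

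(ii) For $i=1$ the sum is zero. Otherwise $S=0$. By Pinsker's inequality and the chain rule, the sum is at most
$$Cl\big(H(Z_i|_n\mid\cG_n)-H(Z_i|_n\mid\cG_\infty)\big),$$
which is $o(n)$ by Lemma \ref{LY}.

(iii) Take the measure $P_k$ on $G_{l'}$, condition it on $\lambda^nG_{l'}$, divide by $\lambda^n$ and reduce modulo $\lambda^l$. The result is the measure $P_{k+n}$ on $G_l$. Also $\Prob(P_k(\{0\})\le\eps)\le|G_{l'}|\eps$, so $M_{l'}(\{0\})>0$ almost surely. We may therefore pass to the limit, and the same operation turns $M_{l'}$ into $B_n(M_l\circ T^n)$.

(iv) For $i=1$, both $Y_k$ and $B_k$ are $\F_k$-measurable. So $B_k^{-1}P_k$ is $\F_k$-measurable up to translation, and $M_l$ is $\F_0$-measurable up to translation.
\end{proof}

When $S=0$, Lemma \ref{LY} gives $\theta=\delta_i\chi_i$.

\subsection{Translation symmetries}
Let $D_l(\omega,\zeta)$ be the distance from $M_l(\omega)$ to its translate by $\zeta$. The first lemma produces approximate symmetries from two pasts and two futures.

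\begin{lemma}\label{quad}
Let $\alpha,\alpha'$ be random pasts and $\beta,\beta'$ random futures such that each of the four resulting sequences has law $\Prob$. Suppose that on an event $\mathcal E$:
\begin{itemize}
\item[(a)] $Z_{\le i}(\alpha,\beta)=Z_{\le i}(\alpha,\beta')$;
\item[(b)] $Z_{<i}(\alpha',\beta)|_n=Z_{<i}(\alpha',\beta')|_n$, and $Y(\alpha',\beta')-Y(\alpha',\beta)=\lambda^k\zeta$ with $\zeta\in E$;
\item[(c)] $\alpha,\alpha'$ share their last $l\chi_i$ letters, or $\beta,\beta'$ share their first $l\chi_i$ letters.
\end{itemize}
Then $\omega=(\alpha',\beta)$ satisfies
$$\Ex\big[1_{\mathcal E}\,D_l(T^k\omega,B_k(\omega)^{-1}\zeta)\big]\le2\,\Ex\|P_{k,n}-P_k\|+o(1),$$
where the last term tends to $0$ as $k\to\infty$, uniformly in the joint law.
\end{lemma}

\begin{proof}
Put $\mu_k=B_k(M_l\circ T^k)$. Write $\approx$ for equality up to $o(1)$ in $L^1(\mathcal E)$. Since $M_l$ can be approximated in $L^1$ by functions of finitely many letters,
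$$M_l(T^k(\alpha,\beta))\approx M_l(T^k(\alpha',\beta)),$$
and likewise for $\beta'$. By (c) and \eqref{hol}, the automorphism $\Theta=B_k(\alpha',\beta)B_k(\alpha,\beta)^{-1}$ of $G_l$ does not change when $\beta$ is replaced by $\beta'$. By (a), $P_k(\alpha,\beta)=P_k(\alpha,\beta')$. Lemma \ref{scenery}(i) now gives
$$\mu_k(\alpha',\beta)\approx\Theta\mu_k(\alpha,\beta)\approx\Theta\mu_k(\alpha,\beta')\approx\mu_k(\alpha',\beta').$$
On the other hand, by (b), $P_{k,n}(\alpha',\beta')$ is the translate of $P_{k,n}(\alpha',\beta)$ by $-\zeta$. Replacing $P_{k,n}$ by $\mu_k$ at these two points costs at most $2\Ex\|P_{k,n}-P_k\|+o(1)$.
\end{proof}

The second lemma turns a random approximate symmetry into a non-random module of exact ones. It uses that $\zeta$ is decided long before time $k$, so that the intervening letters move it around.

\begin{lemma}\label{mix}
Fix $l$ and $c>0$. Suppose that for infinitely many $k$ we have a random pair $(\omega,\zeta)\in\Omega\times G_l$, where $\omega$ has law $\Prob$, such that:
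\begin{itemize}
\item[(1)] the probability that $\|\zeta\|\ge c$ is bounded away from $0$;
\item[(2)] for every $\eps>0$ there is $n$, independent of $k$, such that the conditional law of $\zeta$ given $\omega$ is $\eps$-close in $L^1$ to an $\F_n$-measurable one;
\item[(3)] $\Ex\,D_l(T^{k-b}\omega,B_{k-b}(\omega)^{-1}\lambda^b\zeta)\to0$ for each $0\le b<l$.
\end{itemize}
Then there is $\zeta_0\in G_l$ with $\|\zeta_0\|\ge c$ such that $R_i\zeta_0$ fixes $M_l$ almost surely.
\end{lemma}

\begin{proof}
Put $e=l\chi_i$. By \eqref{hol}, the action of $B_1$ on $G_l$ depends only on $\omega_{1-e},\dots,\omega_1$. So for fixed $z\in G_l$, the states
$$(\omega_{k-e+1},\dots,\omega_k;\,B_k^{-1}z)\in\A^e\times G_l$$
form a finite Markov chain. It preserves the uniform measure, so all states are recurrent. They split into cyclic classes, which one step of the chain permutes.

Put $B(h)=\lambda^{-|h|}A_i(h)$ for a word $h$ of length $|h|$. Since $m(v(\alpha)a^e)=a^e$, reading $a^e$ leads from $(w;z)$ to $(a^e;B(a)^{-e}z)$, whatever $w$ is. So each cyclic class has the form $\A^e\times\mathsf C$. The norm is constant on each $\mathsf C$. Let $\pi$ be the permutation of the sets $\mathsf C$ induced by one step. Reading $h$ from $(a^e;z)$ changes $z$ to $B(h)^{-1}z$. Therefore
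\begin{equation}\label{class}
B(h)\,\mathsf C=\pi^{-|h|}\mathsf C.
\end{equation}

Let $\bar D_b(\mathsf C)$ be the average of $\Ex D_l(\omega,\lambda^bz)$ over $z\in\mathsf C$. For $z\in\mathsf C$ and fixed $n$ we have
\begin{equation}\label{conv}
\Ex\big[D_l(T^k\omega,\lambda^bB_k^{-1}z)\mid\F_n\big]-\bar D_b(\pi^k\mathsf C)\to0\quad\text{in }L^1.
\end{equation}
If $D_l$ is replaced by a function of $z$ and finitely many letters, this is the convergence theorem for finite Markov chains. The general case follows by approximation in $L^1$, as $G_l$ is finite.

By (1), pass to a subsequence on which $\pi^k$ is constant and $\zeta$ takes a fixed value $z$, with $\|z\|\ge c$, with probability bounded away from $0$. Let $\mathsf C$ be the image under $\pi^k$ of the class of $z$. By (2), (3) and \eqref{conv}, $\bar D_b(\pi^{-b}\mathsf C)=0$ for $b<l$. This is trivially true for $b\ge l$. So every element of $\bigcup_{b\ge0}\lambda^b\pi^{-b}\mathsf C$ fixes $M_l$ almost surely. By \eqref{class} this union is stable under every $A_i(h)=\lambda^{|h|}B(h)$. The group it generates therefore contains $R_i\zeta_0$ for each $\zeta_0\in\mathsf C$.
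\end{proof}

\section{Zariski dense representations}\label{s.A}

\begin{prop}\label{satA}
In setting \textup{(A)}, let $\A$ be a Schottky system that generates a full group, and let $0<i<r$. If $H_i>H_r$, then $\delta_i=d_i$.
\end{prop}

\begin{proof}
\emph{Step 1: two futures.} Let $(\alpha,\beta)$ and $(\alpha,\beta')$ have law $\Prob$ and be conditionally independent given $\alpha$ and $Z_{\le i}$. Call their coordinates $Z$ and $Z'$, so that $Z_{\le i}=Z'_{\le i}$. Since $H_i>H_r$, the variable $Z$ is not a function of $\alpha$ and $Z_{\le i}$. So there are $j>i$ and $c_1>0$ such that
$$\mathcal E=\{Z_{<j}=Z'_{<j},\ \|Z'_j-Z_j\|\ge c_1\}$$
has positive probability. Put $y=Z'_j-Z_j$ on $\mathcal E$, and $y=0$ elsewhere.

\emph{Step 2: two pasts.} For a large integer $\tau$ put $t=\tau\chi_i$ and $k=\tau(\chi_j-\chi_i)$. Write $\alpha=\alpha_0h$ with $|h|=t$. Let $\alpha'=\alpha_0'h$, where the past $\alpha_0'$ is independent of everything else. All four sequences then have law $\Prob$. With $g=v(\alpha_0)h$ and $p=v(\alpha_0)^{-1}u(g)\in J$, formula \eqref{prod} gives
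$$w:=v(\alpha')v(\alpha)^{-1}=m(g)^{-1}\,v\big(v(\alpha_0')p\big)\,m(g).$$
So the block $w_{bb'}$ has norm at most $q^{-t(\chi_{b'}-\chi_b)}$ for $b<b'$.

The coordinates of $(\alpha',\beta)$ and $(\alpha',\beta')$ are $wZ$ and $wZ'$, for the projective action of $w$. On $\mathcal E$ the two denominators are $1+O(q^{-t})$ and differ by $O(q^{-t\chi_j})$. Hence, on $\mathcal E$ and for $1\le b\le i$,
\begin{equation}\label{drift}
(wZ')_b-(wZ)_b=w_{bj}\,y+O\big(q^{-t(\chi_j-\chi_b)-t}\big).
\end{equation}
Fix $l$ and let $\tau$ be large. By \eqref{drift}, conditions (a)--(c) of Lemma \ref{quad} hold on $\mathcal E$ for every $n\le(k+\tau)\chi_i$, and the class of $\zeta$ in $G_l$ is $\lambda^{-k}w_{ij}y$. We define $\zeta\in G_l$ everywhere by this formula.

\emph{Step 3: the hypotheses of Lemma \ref{mix}.} Let $p\in J$ and $0\ne z\in V_j$. The rational map $h'\mapsto v(h'p)_{ij}z$ on $\PGL_d$ is not identically zero, so it is nonzero at some $h'\in\A^*$. Since $v(h'p)=v(v(h')p)$, the vector $v(v(\alpha_0')p)_{ij}z$ is nonzero for $\alpha_0'=\cdots aah'$. By continuity and compactness there is $c_2>0$ such that, for all $p$ and $z$,
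$$\|v(v(\alpha_0')p)_{ij}z\|\ge c_2\|z\|$$
with probability at least $c_2$ over $\alpha_0'$. The blocks of $m(g)$ are similarities. Hence $\|\lambda^{-k}w_{ij}y\|\ge c:=c_1c_2$ with probability at least $c_2\Prob(\mathcal E)$. This gives (1) for all large $l$, with $c$ independent of $l$.

The element $\zeta$ is a function of $\alpha$, $\alpha'$ and $y|_{l\chi_i}$. The conditional law of $y|_{l\chi_i}$ given $(\alpha,\alpha',\beta)$ is its conditional law given $(\alpha,\beta)$, which does not depend on $\tau$. Approximate it in $L^1$ by a function of $\alpha$ and finitely many letters of $\beta$. Since $(\alpha,\alpha')$ is independent of $\beta$, this gives (2) for $\omega=(\alpha',\beta)$.

For large $n$, the number of $\tau$ with $(k+l)\chi_i\le n\le(k+\tau)\chi_i$ is at least a fixed positive multiple of $n$. By Lemma \ref{scenery}(ii), we can choose one of them for each $n$ so that
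$$\sum_{b<l}\Ex\|P_{k-b,n}-P_{k-b}\|\to0.$$
Lemma \ref{quad}, applied with $k-b$ and $\lambda^b\zeta$, now gives (3).

\emph{Step 4: conclusion.} By Lemma \ref{mix}, $M_l$ is fixed by $R_i\zeta_0$ for some $\zeta_0$ with $\|\zeta_0\|\ge c$. By Proposition \ref{ring}, $R_i\zeta_0\supset\lambda^{l_0}G_l$, with $l_0$ independent of $l$. So
$$l\delta_i\chi_i=\Ex H(M_l)\ge(l-l_0)d_i\chi_i.$$
Letting $l\to\infty$ gives $\delta_i=d_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $0\le s<h^\Aff_\rho$ and take $\A$ from Corollary \ref{system}. Put $\delta=\sum_i\delta_i$. By Proposition \ref{satA}, $\delta_i=d_i$ whenever $\delta_j>0$ for some $j>i$. Together with $0\le\delta_i\le d_i$, this gives the first equality in
$$-\log\varphi^\delta(\chi)=\sum_i\delta_i\chi_i=H_0-H_r\ge\log(|\A|/C_0)\ge-\log\varphi^s(\chi).$$
So $\delta\ge s$, and $\Hff(\Lambda)\ge s$ by Lemma \ref{LY}(iii). Proposition \ref{upper}(i) completes the proof.
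\end{proof}

\section{Representations with arbitrary Zariski closure}\label{s.B}

We now work in setting (B). Here the leading term in \eqref{drift} may vanish, so we find the displacement by counting entropy. Recall that $\kk=R_1[1/\lambda]$, and note that $Z_1=f(v(\alpha)x(\beta))$. Let $S_\A$ be the $\kk$-span of the numbers $f(hV_0)$, $h\in\A^*$.

\begin{prop}\label{satB}
Let $\A=\Sigma_{n\chi^0}$, with $a=g_0^n$. If $H_1>H_2$, then $\delta_1\ge\Hff(S_\A)$.
\end{prop}

Write $\theta(S)$ for the entropy rate in Lemma \ref{scenery}, so that $\theta(0)=\delta_1\chi$. Fix a $\kk$-subspace $S$ that does not contain $S_\A$. We will find $S'\supset S$ with $\dim_\kk S'/S=1$ and
\begin{equation}\label{step}
\theta(S)\ge\theta(S')+\chi/[\K:\kk].
\end{equation}
The proposition follows by iterating \eqref{step} from $S=0$ until $S\supset S_\A$.

\subsection{Finitely many projections separate points}
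For $x\in\Bs$, let $Y(\alpha,x)\in E$ be the class of $f(v(\alpha)x)$.

\begin{lemma}\label{sep}
There are pasts $\alpha_1,\dots,\alpha_p$ and $c>0$ such that $\Phi(x)=(Y(\alpha_b,x))_b\in E^p$ has the following properties, for $x,x'\in\Bs$.
\begin{itemize}
\item[(i)] $\|Y(\alpha,x)-Y(\alpha,x')\|$ is at most $c^{-1}\|\Phi(x)-\Phi(x')\|$ for all $\alpha$. It is at least $c\|\Phi(x)-\Phi(x')\|$ for a set of $\alpha$ of probability at least $c$.
\item[(ii)] $\|\Phi(gx)-\Phi(gx')\|\ge c\|\Phi(x)-\Phi(x')\|$ for $g\in\A$.
\item[(iii)] $\Phi$ is injective on the set of points $x(\beta)$ for which $\beta$ contains every word.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Nm:\K\to\kk$ be the norm. Since $\Nm(z)/z$ is a polynomial map over $\kk$, the formula
$$Q(x,x')=\Nm(x_0x_0')\,\big(f(x)-f(x')\big)\bmod S$$
defines a $\kk$-polynomial map $\K^d\times\K^d\to\K/S$. Rescaling $x$ or $x'$ multiplies it by an element of $\kk^\times$. Let $\mathcal Q$ be the $\kk$-span of the coordinates of the maps $Q\circ h$, where $h\in\A^*$ acts diagonally. This space is finite-dimensional and stable under $\A$, so it is stable under the group generated by $\A$.

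We have $Q\circ h=\Nm(m_0(h))^2A_1(h)\,Q\circ v(h)$, with $A_1(h)\in\kk$. So $\mathcal Q$ is also spanned by the coordinates of the maps $Q\circ v(\alpha)$. Finitely many pasts $\alpha_b$ suffice. Then $\|\Phi(x)-\Phi(x')\|$ is comparable to the norm of evaluation at $(x,x')$ on $\mathcal Q$, where $x_0=x_0'=1$. Part (ii) follows from the invariance of $\mathcal Q$. Part (i) follows from the continuity of $\alpha\mapsto Q\circ v(\alpha)$ and the compactness of $\P(\mathcal Q^*)$.

For (iii), let $x=x(\beta)$, where $\beta$ contains every word. Suppose that $\Phi(x')=\Phi(x)$ for some $x'\ne x$ in $\Lambda\cap\Bs$. Then $(x,x')$ lies in the zero set of $\mathcal Q$ in $\P(\K^d)^2$, which is closed and invariant.

Given $h\in\A^*$, choose prefixes $\eta_j$ of $\beta$ that end in $a^j$ and are followed by $ha^j$. Then $\eta_j^{-1}x\to hV_0$. Also $U_1(\eta_j)\to x$ and $U_{d-1}(\eta_j^{-1})\to\xi^{d-1}(\gamma_0^-)$. By (F1) and the convergence property of the action of $\G$ on $\partial\G$, it follows that $\eta_j^{-1}x'\to z:=\xi^1(\gamma_0^-)$. So $\mathcal Q$ vanishes at $(hV_0,z)$ for every $h\in\A^*$.

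Some $g\in\A$ moves $z$. Otherwise $\A$ would also fix $V_0=\xi^1(\gamma_0^+)$, since $\G$ is hyperbolic, and then $S_\A=0$. By transversality $f(gz)$ is defined. The vanishing of $Q\circ ga^j$ at $(hV_0,z)$ and at $(V_0,z)$ gives
$$f(ga^jhV_0)\equiv f(gz)\equiv f(ga^jV_0)\pmod S.$$
Dividing the difference by $A_1(ga^j)$, we get $f(v(ga^j)hV_0)\in S$. Since $v(ga^j)\to1$, this yields $f(hV_0)\in S$ for all $h$. That contradicts $S\not\supset S_\A$.
\end{proof}

\subsection{Proof of Proposition \ref{satB}}
\emph{Step 1: branching.} Let $\Phi_k$ be $\Phi(x(\beta))$ modulo $\lambda^k$. By Lemma \ref{sep}(iii), $H(\omega_1\mid\F_0,\Phi_k)\to H_2$. By Lemma \ref{sep}(ii), there is an integer $C$ such that $\F_t$ and $\Phi_k$ determine $\Phi_{k-Ct}\circ T^t$. The chain rule gives
$$H(\omega_1,\dots,\omega_t\mid\F_0,\Phi_{Ct})\le tH_2+o(t),\qquad H(\omega_1,\dots,\omega_t\mid\F_0,Z_1)=tH_1.$$
Therefore $H(\Phi_{Ct}\mid\F_e,Z_1)\ge t(H_1-H_2)-o(t)$ for each fixed $e\ge0$. So there is $c_1>0$, independent of $e$, such that
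$$H(\Phi_{k+1}\mid\F_e,Z_1,\Phi_k)\ge c_1\quad\text{for infinitely many }k.$$

For such $k$, let $(\alpha,\beta)$ and $(\alpha,\beta')$ be conditionally independent given $\F_e$, $Z_1$ and $\Phi_k$. Given $\Phi_k$, the variable $\Phi_{k+1}$ takes boundedly many values. So its values at $\beta$ and $\beta'$ differ with probability bounded below, independently of $e$ and $k$. Let $\alpha'$ be an independent past. By Lemma \ref{sep}(i), after decreasing $k$ by a constant,
\begin{equation}\label{branch}
Y(\alpha',\beta')-Y(\alpha',\beta)=\lambda^k\zeta,\qquad\zeta\in E,\qquad\Prob(\|\zeta\|\ge c_2)\ge c_2.
\end{equation}
Here $c_2>0$ does not depend on $e$ or $k$.

\emph{Step 2: symmetries.} Fix $l$ with $|\lambda|^l<c_2$, and let $j\ge l$. Put $l'=l+j$ and $e=l'\chi$. Apply Lemma \ref{quad} to \eqref{branch}, with $l'$, $k-j$ and $\lambda^j\zeta$ in place of $l$, $k$ and $\zeta$. As $i=1$, its error term is $o(1)$. Letting $k\to\infty$ and using stationarity, we see that the function
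$$\omega\mapsto\min\{D_{l'}(\omega,\lambda^j\zeta):\zeta\in E,\ \|\zeta\|\ge c_2\}$$
vanishes with probability at least $c_2$.

On that event choose a minimizing $\zeta$, and put $\zeta=0$ elsewhere. By Lemma \ref{scenery}(iv) the choice can be made $\F_0$-measurable. By Lemma \ref{scenery}(iii),
$$D_l(T^{j-b}\omega,B_{j-b}^{-1}\lambda^b\zeta)=0\qquad\text{for }0\le b<l.$$
Lemma \ref{mix}, with $j\to\infty$, gives $\zeta_l\in E$ of norm at least $c_2$ such that $R_1\zeta_l$ fixes $M_l$. Let $\zeta_\infty\ne0$ be a limit point of the $\zeta_l$. By Lemma \ref{scenery}(iii) with $n=0$, the module $R_1\zeta_\infty$ fixes every $M_l$.

\emph{Step 3: entropy.} Let $S'$ be the preimage of $\kk\zeta_\infty$ in $\K$. Use primes for the objects attached to $S'$, and let $\bar M_l$ be the image of $M_l$ in $G_l'$. The image of $R_1\zeta_\infty$ in $G_l$ lies in the kernel of $G_l\to G_l'$. Since $R_1$ is open in $\kk$,
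$$H(M_l)\ge H(\bar M_l)+l\chi/[\K:\kk]-O(1).$$
Since $Y_k$ is $\F_k$-measurable,
$$\Ex H(\bar M_l)=\lim_kH(Y'_{k+l}\mid\F_0,Y_k)\ge\lim_kH(Y'_{k+l}\mid\F_k)=H(Y'_l\mid\F_0).$$
Dividing by $l$ and letting $l\to\infty$ proves \eqref{step}. \qed

\subsection{Proof of Theorem \ref{B}}
By Proposition \ref{upper} it suffices to prove $\Hff(\Lambda)\ge\min\{h^{\sr_1}_\rho,\kappa_\rho\}$. Let $0\le s<h^{\sr_1}_\rho$ and take $\A=\Sigma_{n\chi^0}$ from Corollary \ref{system}. If $H_1=H_2$, then $\delta_1\ge\log(|\A|/C_0)/\chi\ge s$. Otherwise $\delta_1\ge\Hff(S_\A)$ by Proposition \ref{satB}. In view of Lemma \ref{LY}(iii), it remains to show that $\liminf_n\Hff(S_\A)\ge\kappa_\rho$. We may assume $S_\rho\ne0$.

Let $\kk_0$ be the closed field generated by $\lambda_0=A_1(g_0)$. The orbit $\Delta V_0$ is dense in $\Lambda$. By transversality, $\eta\in\Delta$ is in the big cell whenever $\eta V_0\ne\xi^1(\gamma_0^-)$. In that case $h=g_0^j\eta g_0^j\in\Sigma$ for large $j$, and $f(hV_0)=\lambda_0^jf(\eta V_0)$. So $S_\rho$ has a $\kk_0$-basis of numbers $f(h_bV_0)$ with $h_b\in\Sigma$.

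Replace each $h_b$ by $h_bg_0^jh_b^{\chi^0-1}$ with $j$ large. This moves $h_bV_0$ arbitrarily little inside $\Lambda$, so we still have a basis, and now $h_b$ has type $n_b\chi^0$ for an integer $n_b$. Put $n_0=\max n_b$. For $0\le j\le n-n_0$, the element $g_0^jh_bg_0^{n-j-n_b}$ belongs to $\A$. Hence
$$\lambda_0^jf(h_bV_0)\in S_\A\qquad\text{for }0\le j\le n-n_0.$$
In characteristic zero, these numbers span $S_\rho$ over $\mathbb Q_p$ once $n$ is large, so $S_\A\supset S_\rho$. In characteristic $p$, we have $\kk_0=\mathbb F_p((\lambda_0))$. The numbers $\lambda_0^jf(h_bV_0)$ with $0\le j<n$ then form a basis of $S_\rho$ over $\mathbb F_p((\lambda_0^n))\subset\kk$. So $\Hff(S_\A)\ge(1-n_0/n)\kappa_\rho$. \qed

\section{Examples}\label{s.ex}

\subsection{Limit sets of dimension $5/4$}
Suppose $q=q_0^2$ is odd. The Hermitian curve in $\P(\mathbb F_q^3)$ has $2n=q_0^3+1$ points, and each tangent line meets it only once. So its $2n$ tangent flags are pairwise transverse. Group them in pairs. Choose $c_j\in\GL_3(\cO)$ whose reduction carries the standard pair of opposite flags to the $j$-th pair. Define a representation of the free group on $\gamma_1,\dots,\gamma_n$ by
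$$\rho(\gamma_j)=c_ja_jc_j^{-1},\qquad a_j\text{ diagonal and close to }\operatorname{diag}(\varpi^{-1},1,\varpi).$$
Modulo $\varpi$, the matrices $\varpi\rho(\gamma_j)^{\pm1}$ have rank one. By transversality, their product along a reduced word is nonzero. So a word of length $k$ has singular values $(q^k,1,q^{-k})$. The number of such words is comparable to $q^{3k/2}$. Thus $\rho$ is Anosov, and
$$h^{\sr_1}_\rho=\tfrac32,\qquad h^\Aff_\rho=\tfrac54.$$
Since $h^{\sr_1}_\rho>1$, none of these representations is $(1,1,2)$-hyperconvex.

An arbitrarily small perturbation of the choice $a_j=\operatorname{diag}(\varpi^{-1},1,\varpi)$ has full image. Let $a_1$ and $a_2$ each generate a Zariski dense subgroup of the diagonal torus. Perturb $c_2$ so that neither $c=c_1^{-1}c_2$ nor $c^{-1}$ has a zero entry. In the basis given by $c_1$, the Lie algebra of the Zariski closure is torus-invariant and contains $cE_{11}c^{-1}$, so it contains every root space. Hence $\rho$ is Zariski dense.

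The function $t(g)=\tr(g)\tr(g^{-1})$ is open on diagonal matrices near $a_1$. Choose $a_3,a_4,a_5$ so that $t(a_j)-t(a_1)$ equals $\eps$, $\eps\varpi$ and $\eps\vartheta$ respectively, where $\eps\ne0$ is small and $\vartheta$ is a primitive $(q-1)$-th root of unity. Every closed field of definition then contains $\varpi$ and $\vartheta$, so it is $\K$. Theorem \ref{A} gives $\Hff(\Lambda)=5/4$.

\subsection{The role of the field}
View one of these full representations over an extension $\K'$ of degree $e\ge2$. It is still Zariski dense, and a word of length $k$ now has singular values $(q^{ek},1,q^{-ek})$. Over $\K'$ we therefore have
$$\Hff(\Lambda)=\frac5{4e}<\frac3{2e}=h^\Aff_\rho=h^{\sr_1}_\rho<1.$$
So the condition on subfields cannot be dropped from Theorem \ref{A}, and $\kappa_\rho$ cannot be replaced by $1$ in Theorem \ref{B}.

\end{document}
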